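\documentclass[11pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\g}{\mathfrak g}
\newcommand{\cay}{\mathfrak c}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sW}{\mathscr W}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Local Langlands Correspondence for Unitary Groups in Arbitrary Characteristic}
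\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local Langlands correspondence, in Vogan's form, for all unitary groups over all non-Archimedean local fields, including function fields of characteristic $2$. It has the ten properties known in characteristic $0$, and they determine it. The proof compares close local fields. Its new ingredient is that the correspondence preserves depth up to a bounded error, uniformly in the field and in every residue characteristic.
\end{abstract}
\maketitle

\section{Introduction}
Over $p$-adic fields, the local Langlands correspondence (LLC) for quasi-split unitary groups is due to Mok \cite{Mok}, who followed Arthur \cite{Art}. The results left pending in those works are supplied by \cite{AGIKMS} and by the recent preprint \cite{HD}. The other unitary groups were treated in \cite{KMSW}. Chen and Zou \cite{CZ} gave a second treatment by theta lifts, and proved a list of ten properties which characterize the correspondence.

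Less is known over local function fields. Genestier and Lafforgue \cite{GLa} attach a semisimple parameter to every irreducible representation, and \cite{GHS} refines it for tempered representations. Gan and Lomel\'i \cite{GLo} study the parameters of quasi-split classical groups through Plancherel measures. Lomel\'i \cite{Lom} constructs base change for generic representations of unitary groups. These works do not describe the $L$-packets. The closest result is that of Ganapathy and Varma \cite{GV}, who obtain the LLC for \emph{split} classical groups, under restrictions on the characteristic, by approximating a function field with $p$-adic fields.

In this paper we remove the hypothesis on the characteristic from the main theorem of \cite{CZ} (Theorem \ref{Main}). There is no condition on $p$, on the ramification of the quadratic extension, or on the Hermitian space. The formal degree conjecture for these groups follows. So does the surjectivity, with finite fibres, of the Genestier--Lafforgue map for quasi-split unitary groups. We take the characteristic $0$ theorem as input. Like \cite{CZ}, we do not prove endoscopic character identities.

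We follow the strategy of \cite{GV}, in which the obstacle is the following. A representation can be moved between two fields only if they are close compared with its level. To recover a whole packet, one must therefore bound the levels of its members in terms of the parameter, uniformly as the $p$-adic field becomes infinitely ramified. For large $p$ such a bound is given by Oi's depth preservation theorem \cite{Oi}. We prove one for all $p$ (Theorem \ref{Uniform}). If a representation contains the character of a congruence subgroup attached to an element $\xi$ of the Lie algebra, then the doubling $\gamma$-factors of its twists compute $|\det(\xi+c)|$ for suitable scalars $c$. When the parameter has much smaller depth, this forces $\xi$ to be almost nilpotent, and then the level can be lowered.

Several ideas come from earlier work. Conductors were read off from characters of congruence subgroups in \cite{BF} for $GL_n$, and in \cite{Kim} for the doubling factors of certain supercuspidal representations. Lowering the level of a nilpotent type is the mechanism of \cite{MP}. The comparison of Hecke algebras is due to Kazhdan \cite{Kaz} and Ganapathy \cite{Ga2}, and working with a convergent sequence of fields is the viewpoint of Li-Huerta \cite{LH}. For split groups, genericity and Plancherel measures over close fields were compared in \cite{Ga1}, and formal degrees in \cite{AK}. We include proofs of the comparisons we need.

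The main theorem is stated in Section 2. Section 3 sets up close fields, and Section 4 proves the depth bound. In Section 5 we compare intertwining operators, Whittaker functionals and doubling integrals. The correspondence is constructed in Section 6 and its properties are verified in Section 7.

\section*{Notation}
Let $F$ be a non-Archimedean local field of any characteristic, with uniformizer $\varpi$. Let $E/F$ be a separable quadratic field extension, with conjugation $x\mapsto\bar x$, quadratic character $\omega_{E/F}$ and norm one group $E^1$. Let $\varpi_E$ be a uniformizer of $E$, let $v$ be the normalized valuation of $E$, and put $|x|=q_E^{-v(x)}$. For a matrix $X$, $v(X)$ is the least valuation of its entries. Fix $\delta,\theta\in E^\times$ with
\[ \delta+\bar\delta=0,\qquad \theta+\bar\theta=1. \]
Fix a non-trivial additive character $\psi$ of $F$, and put $\psi_E(x)=\psi(x+\bar x)$. For a character $\mu$ of $E^1$ put $\wt\mu(x)=\mu(x/\bar x)$. Representations are smooth and complex, and induction is normalized. The parameter of an irreducible representation $\tau$ of $GL_k(E)$ is $\phi_\tau$, and $\tau_s=\tau|\det|^s$.

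\section{Local Langlands Correspondence}
We give the definitions in a form that never divides by $2$. In characteristic $0$ they agree with those of \cite{CZ}.

\subsection{Hermitian and skew-Hermitian spaces}
Scaling a form by $\delta$ changes its type but not its unitary group. So in dimension $n$ we consider only $\varepsilon$-Hermitian spaces with $\varepsilon=(-1)^{n-1}$. For $n\geq1$ there are two of them. The space $V^+$ is a sum of hyperbolic planes and, if $n$ is odd, the line $\langle1\rangle$. The other is $V^-$. For $n=0$ there is only $V^+$. For $V=V^\pm$ we take matrices in a Witt basis: $v_1,\dots,v_r$, then an orthogonal basis of an anisotropic kernel $V_{an}$, then $v_r^*,\dots,v_1^*$, where $\langle v_j,v_l^*\rangle=\delta_{jl}$.

Let $G=U(V)$ and $\g=\{X\in\End V: X+X^*=0\}$. The form $\tr(XY)$ is $F$-valued and non-degenerate on $\g$. The Cayley transform
\[ \cay(X)=(1+\theta X)(1-\bar\theta X)^{-1} \]
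identifies dense open subsets of $\g$ and $G$. Its inverse is $g\mapsto(g-1)(\theta+\bar\theta g)^{-1}$, and
\begin{equation}\label{cayley}
\cay(X)-\cay(Y)=(1-\bar\theta Y)^{-1}(X-Y)(1-\bar\theta X)^{-1}.
\end{equation}
We give $\g$ the self-dual measure for $\psi(\tr XY)$, and $G$ the Haar measure that corresponds to it near $1$. Put $K(a)=\{g\in G:v(g-1)\geq a\}$. The \emph{level} $\ell(\pi)$ of $\pi\in\Irr G$ is the least $a\geq1$ with $\pi^{K(a)}\neq0$.

\subsection{Langlands parameters and component groups}
Let $\Phi(n)$ be the set of classes of $n$-dimensional semisimple representations of $WD_E=W_E\times SL_2(\mathbb C)$ that are conjugate self-dual of sign $(-1)^{n-1}$. Write $\phi=\bigoplus m_j\phi_j$ with the $\phi_j$ irreducible and distinct. The component group $\cS_\phi$ is the $\mathbb Z/2\mathbb Z$-vector space with a basis element $a_j$ for each $\phi_j$ that is conjugate self-dual of sign $(-1)^{n-1}$. Put $z_\phi=\sum m_ja_j$. For $a\in\cS_\phi$ let $\phi^a$ be the sum of the $\phi_j$ for which $a_j$ occurs in $a$. The parameter is \emph{tempered} if $\phi(W_E)$ is bounded, and \emph{square-integrable} if $\phi=\phi^{z_\phi}$.

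Let $t_1,\dots,t_n\geq0$ be the slopes of $\phi|_{W_E}$, that is, its breaks in the upper numbering. The \emph{depth} is $d(\phi)=\max t_j$. We write $\phi^{ss}$ for the representation $w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ of $W_E$.

\subsection{Whittaker data}
Let $N$ be the upper triangular unipotent subgroup of $U(V^+)$, and $m=[n/2]$. The Whittaker datum $\sW=\sW_\psi$ is the class of
\[
\psi_N(u)=\begin{cases}\psi_E(u_{1,2}+\dots+u_{m-1,m})\,\psi(u_{m,m+1})& n\text{ even},\\ \psi_E(u_{1,2}+\dots+u_{m,m+1})& n\text{ odd}.\end{cases}
\]
For $GL_k(E)$ we use $\psi_N(u)=\psi_E(u_{1,2}+\dots+u_{k-1,k})$.

\subsection{Local factors}\label{factors}
\emph{Plancherel measures.} Write $V=X\oplus V_0\oplus X^*$, with $X$ spanned by $v_1,\dots,v_k$. Let $P=MU$ be the stabilizer of $X$, so that $M=GL_k(E)\times U(V_0)$. Let $w_P$ be the identity on $V_0$ and send $v_j\mapsto-\varepsilon v_j^*$, $v_j^*\mapsto-v_j$ for $j\leq k$. Define $J\in GL(X)$ by $Jv_j=(-1)^{j-1}v_{k+1-j}$. As in \cite[\S5.2]{CZ}, put
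\[ \wt w=w_P\cdot\big((-1)^{\lceil n/2\rceil}J,\ (-1)^k1_{V_0}\big). \]
The pairing $\psi(\tr XY)$ gives a self-dual measure on $\mathrm{Lie}\,U\times\mathrm{Lie}\,\overline U$, which $\cay$ carries to $U\times\overline U$. Let $du$ be the Haar measure on $U$ whose product with its $\wt w$-conjugate is this measure. For $\sigma_s=\tau_s\boxtimes\pi_0$, the operator
\[ \cM(\wt w,\sigma_s)\varPhi(g)=\int_U\varPhi(\wt w^{-1}ug)\,du \]
maps $\Ind_P^G\sigma_s$ to $\Ind_P^Gw\sigma_s$, where $w\sigma_s(m)=\sigma_s(\wt w^{-1}m\wt w)$. It is rational in $q_E^s$ \cite[IV.1.1]{Wal}. The Plancherel measure is defined by $\cM(\wt w^{-1},w\sigma_s)\cM(\wt w,\sigma_s)=\mu_\psi(\sigma_s)^{-1}$.

\emph{Standard $\gamma$-factors.} Let $V^\square=V\oplus V$, with the form negated on the second summand. The diagonal $V^\Delta$ and $\{(\theta x,-\bar\theta x)\}$ are complementary Lagrangians. Let $P^\square\subset U(V^\square)$ be the stabilizer of $V^\Delta$. For a character $\chi$ of $E^\times$, induce the character $(\chi|\cdot|^s)\circ\det$ of $GL(V^\Delta)$ from $P^\square$. The map $g\mapsto P^\square(g,1)$ is an open embedding of $G$ in $P^\square\backslash U(V^\square)$ with dense image. For $f\in C_c^\infty(G)$ let $\varPhi_{f,s}$ be the section supported on this image with $\varPhi_{f,s}(g,1)=f(g)$. For $\mathrm{Re}\,s\gg0$, the standard intertwining operator satisfies
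\begin{equation}\label{kernel}
\cM(s)\varPhi_{f,s}(g,1)=\kappa(s)(D_s*f)(g),\qquad D_s(y)=\chi(\det(y-1))\,|\det(y-1)|^{s-n/2},
\end{equation}
with $\kappa(s)\neq0$ independent of $f$. To see this, write $\wt w^{-1}u=p\cdot(y^{-1},1)$. Since $u$ acts trivially on $V^\square/V^\Delta$, the determinant of $p$ on $V^\Delta$ is a constant multiple of $\det(y-1)$. Moreover $\delta_{P^\square}(p)\,du$ is a Haar measure in $y$.

Write $(g,1)=pk$ in an Iwasawa decomposition, and put $h(g)=|\det(p|V^\Delta)|^{-1}$. Up to bounded factors $h(g)$ is the largest absolute value of a minor of $g^{-1}$, so $h$ is proper and bounded below. Expanding in sections whose restriction to the maximal compact subgroup is independent of $s$, we get a finite sum
\begin{equation}\label{expand}
\cM(s)\varPhi_{f,s}(g,1)=\sum_l\alpha_l(s)\,u_l(g)\,h(g)^s,
\end{equation}
with $\alpha_l$ rational in $z=q_E^s$ and $u_l$ locally constant. Its Laurent expansion at $z=0$ is therefore $\sum_jf^{(j)}(g)z^j$ with $f^{(j)}\in C_c^\infty(G)$. By \eqref{kernel}, the map $f\mapsto f^{(j)}$ commutes with left and right translations. So for irreducible $\pi$ there are scalars $\Gamma_j$ with $\pi(f^{(j)})=\Gamma_j\pi(f)$ for all $f$. Put $\Gamma(s,\pi,\chi)=\sum\Gamma_jz^j$. This is the proportionality factor in the functional equation of the doubling integrals (\cite{LR}; see \cite{Kak} for odd characteristic). With $\omega_\pi$ the central character and $\mathbf 1$ the trivial representation, define
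\begin{equation}\label{gamma}
\gamma(s+\tfrac12,\pi,\chi,\psi)=\omega_\pi(-1)\,\frac{\Gamma(s,\pi,\chi)}{\Gamma(s,\mathbf 1,\chi)}\prod_{j=1}^n\gamma\big(s+\tfrac12+\tfrac{n+1}2-j,\chi,\psi_E\big).
\end{equation}
In characteristic $0$ this is the factor of \cite{LR} and \cite[\S10]{GI1} used in \cite{CZ}. Indeed, that factor is $\omega_\pi(-1)\Gamma(s,\pi,\chi)$ times a function independent of $\pi$, and its value for $\mathbf 1$ is the product in \eqref{gamma}. We shall see that the denominator is non-zero in all characteristics.

\subsection{Main Theorem}
\begin{theorem}\label{Main}
Let $F$ be any non-Archimedean local field. There is a unique family of bijections
\[ \{(\phi,\eta):\phi\in\Phi(n),\ \eta\in\widehat{\cS_\phi}\}\longrightarrow\Irr U(V^+)\sqcup\Irr U(V^-),\qquad(\phi,\eta)\mapsto\pi(\phi,\eta), \]
indexed by $n\geq0$, with the following properties. We write $\pi=\pi(\phi,\eta)$.
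\begin{enumerate}
\item $\pi$ is square-integrable if and only if $\phi$ is.
\item $\pi$ is tempered if and only if $\phi$ is.
\item $\gamma(s,\pi,\chi,\psi)=\gamma(s,\phi\chi,\psi_E)$ for every character $\chi$ of $E^\times$.
\item For every discrete series $\tau$ of $GL_k(E)$,
\begin{align*}
\mu_\psi(\tau_s\boxtimes\pi)={}&\gamma(s,\phi_\tau\otimes\phi^\vee,\psi_E)\,\gamma(-s,\phi_\tau^\vee\otimes\phi,\psi_E^{-1})\\
&\times\gamma(2s,As^{(-1)^n}\circ\phi_\tau,\psi)\,\gamma(-2s,As^{(-1)^n}\circ\phi_\tau^\vee,\psi^{-1}),
\end{align*}
where $As^\pm$ are the two Asai representations.
\item $\pi$ is a representation of $U(V^\epsilon)$ for $\epsilon=\eta(z_\phi)$.
\item For tempered $\phi$, $\pi$ is a $\sW$-generic representation of $U(V^+)$ if and only if $\eta=1$.
\item \textbf{(Local intertwining relation)} Let $\phi=\phi_\tau\oplus\phi_0\oplus(\phi_\tau^c)^\vee$, where $\tau$ is a unitary discrete series of $GL_k(E)$, $\phi_0$ is tempered, and $c$ denotes Galois conjugation. Let $\pi_0=\pi(\phi_0,\eta_0)$ and $\epsilon=\eta_0(z_{\phi_0})$. Then
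\[ \Ind_P^{U(V^\epsilon)}(\tau\boxtimes\pi_0)=\bigoplus_{\eta|_{\cS_{\phi_0}}=\eta_0}\pi(\phi,\eta). \]
If $\phi_\tau$ is conjugate self-dual, the operator $R(w,\tau\boxtimes\pi_0)$ of Section \ref{NIO} is defined. It acts on $\pi(\phi,\eta)$ by $\epsilon^k\eta(a_\tau)$ if $\phi_\tau$ has sign $(-1)^{n-1}$, and by $\epsilon^k$ otherwise. Here $a_\tau\in\cS_\phi$ corresponds to $\phi_\tau$.
\item \textbf{(Langlands quotients)} Let $\phi=\rho\oplus\phi_0\oplus(\rho^c)^\vee$ with $\phi_0$ tempered and $\rho=\bigoplus_{j=1}^r\phi_{\tau_j}|\cdot|^{s_j}$, where the $\tau_j$ are unitary discrete series and $s_1\geq\dots\geq s_r>0$. Then $\pi$ is the unique irreducible quotient of the representation induced from $(\tau_1)_{s_1}\boxtimes\dots\boxtimes(\tau_r)_{s_r}\boxtimes\pi(\phi_0,\eta)$.
\item $\pi\otimes(\mu\circ\det)=\pi(\phi\wt\mu,\eta)$ for every character $\mu$ of $E^1$.
\item $\pi^\vee=\pi(\phi^\vee,\eta\nu)$, where $\nu(a)=\omega_{E/F}(-1)^{\dim\phi^a}$ for $n$ even and $\nu=1$ for $n$ odd.
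\end{enumerate}
The parameter $\cL(\pi)=\phi$ is independent of $\psi$, and $\mathcal J_\sW(\pi)=\eta$ depends on $\psi$ only through $\sW$.
\end{theorem}

Our starting point is the following.

\begin{theorem}[{\cite[Theorem 2.5.1]{CZ}}]\label{Char0}
Theorem \ref{Main} holds when $F$ has characteristic $0$.
\end{theorem}

We shall also prove the next statement, for every $F$.

\begin{theorem}\label{Depth}
There is a constant $C$, depending only on $E/F$ and the chosen bases of $V^\pm$, such that $|\ell(\pi)-d(\cL(\pi))|\leq C$ for all $\pi\in\Irr U(V^\pm)$.
\end{theorem}

\section{Close local fields}
\subsection{Approximating sequences}
If $F$ has characteristic $0$, put $F_i=F$ for all $i\geq1$. If $F=\mathbb F_q((\varpi))$, let $F_i$ be obtained by adjoining $\varpi_i=p^{1/i}$ to the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. In both cases $\cO_{F_i}/\varpi_i^i\simeq\cO_F/\varpi^i$, with $\varpi_i\mapsto\varpi$.

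A sequence $x_i\in F_i$ is \emph{bounded} if its valuations are bounded below. We write $x_i\to x\in F$ if there is $b$ such that, for each $k$, the elements $\varpi_i^bx_i$ and $\varpi^bx$ are integral and correspond modulo the $k$-th powers of the uniformizers for large $i$. Limits respect the field operations, every element of $F$ is a limit, and every bounded sequence has a convergent subsequence. So an assertion about points of bounded sets can be tested on convergent sequences: if it fails for infinitely many $i$, extract a convergent sequence of counterexamples. We call this argument \emph{compactness}.

Write $\cO_E=\cO_F[\alpha]$, where the minimal polynomial of $\alpha$ is Eisenstein or irreducible modulo $\varpi$. Approximating its coefficients gives $E_i=F_i[\alpha_i]$ with $\cO_{E_i}/\varpi_i^i\simeq\cO_E/\varpi^i$ for large $i$, after a harmless reindexing. Choose $\varpi_{E_i}\to\varpi_E$, and $\delta_i\to\delta$, $\theta_i\to\theta$ of traces $0$ and $1$. Choose $\psi_i$ of the same conductor as $\psi$, with $\psi_i(x_i)=\psi(x)$ for large $i$ whenever $x_i\to x$.

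Approximating the Gram matrix of $V_{an}$ gives spaces $V_i$ with Witt bases. For large $i$ the spaces $V_{an,i}$ are anisotropic and their unitary groups are uniformly bounded. Otherwise rescaling would produce an isotropic vector in $V_{an}$. Likewise $V_i$ has the same sign as $V$.

In this section $G$ is a finite product of groups $U(V)$ and $GL_k(E)$, and $G_i$ is its analogue over $F_i$. Convergence refers to the entries of $(g,g^{-1})$. Every $X\in\g$ is a limit, since $X=\theta X-(\theta X)^*$. Hence so is every element of $U(V)$, because the image of $\cay$ generates this group.

For $f\in C_c^\infty(G)$ there are $f_i\in C_c^\infty(G_i)$, with uniformly bounded supports, such that $f_i(g_i)=f(g)$ for large $i$ whenever $g_i\to g$. Indeed, extend $f$ to a Schwartz function on the ambient matrix space. The extension is a function on a finite quotient of lattices, so it can be read over $F_i$. By compactness, $f_i$ is unique for large $i$.

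In particular a compact open subgroup $K$ gives subgroups $K_i$, with the same inclusions and finite quotients, and $(1_{gK})_i=1_{g_iK_i}$. The measures of Section 2 are defined by convergent data, so $\vol K_i=\vol K$. (Give $GL_k(\cO_E)$ volume $1$.) Thus $\int f_i=\int f$ and $(f*f')_i=f_i*f_i'$ for large $i$. The same remarks apply to unipotent radicals.

\subsection{Parameters}\label{Deligne}
Fix $d$. For large $i$, Deligne \cite[\S3]{Del} identifies the quotients of $W_F$ and $W_{F_i}$ by a high ramification subgroup. This identification matches $W_E$ with $W_{E_i}$ and restricts there to the identification for $E$ and $E_i$. It respects the upper numbering, class field theory, and the local constants for $\psi$ and $\psi_i$. We obtain a bijection $\rho\mapsto\rho_i$ between representations of $WD_E$ and of $WD_{E_i}$ of depth at most $d$. It preserves linear algebra operations, slopes, temperedness, conjugate self-duality and its sign, component groups, and all the Galois-theoretic factors used in this paper.

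\subsection{Hecke algebras}
Let $P_0=M_0N$ be the standard minimal parabolic subgroup. Then $M_0=M_0^1\times A$, where $M_0^1$ is compact and $A$ is the lattice of elements that are trivial on $V_{an}$ and multiply each $v_j$ (each basis vector, for $GL_k$) by a power of $\varpi_E$. Identify $A$ with $A_i$. Let $A^+$ be the finitely generated monoid of dominant elements, which contract $N$. Let $K_0\supset M_0^1$ be the stabilizer of a special vertex in the standard apartment, so that $G=K_0A^+K_0=P_0K_0$ \cite[\S3.3]{Tits}.

Call an open normal subgroup $K$ of $K_0$ \emph{good} if it has an Iwahori factorization for each standard parabolic subgroup, and
\[ t(K\cap N)t^{-1}\subset K,\qquad t^{-1}(K\cap\overline N)t\subset K\qquad(t\in A^+). \]
The Moy--Prasad subgroups show that there are arbitrarily small good subgroups. By compactness, for large $i$ the subgroup $K_i\subset K_{0,i}$ has these properties too, $M_{0,i}^1\subset K_{0,i}$, and $K_{0,i}/K_i=K_0/K$. We also have
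\begin{equation}\label{Iwasawa}
G_i=P_{0,i}K_{0,i};\quad\text{if }g_i\to g=pk,\text{ then }g_i=p_ik_i\text{ with }p_i\to p,\ k_i\to k.
\end{equation}
Indeed, let $\mathcal F$ be the flag defining $P_0$. For any $g_i\in G_i$, a subsequence of the flags $g_i^{-1}\mathcal F_i$ converges to some $k^{-1}\mathcal F$ with $k\in K_0$. Choose $k_i'\to k$. Then $k_i'g_i^{-1}\mathcal F_i\to\mathcal F$, so this flag equals $\bar n_i\mathcal F_i$ with $\bar n_i\in\overline N_i$ and $\bar n_i\to1$. Take $k_i=\bar n_i^{-1}k_i'$.

For good $K$, let $\cH=\cH(G,K)$ and $\cH_i=\cH(G_i,K_i)$. Put $[g]=1_{KgK}/\vol(KgK)$.

\begin{proposition}\label{Hecke}
For large $i$ there is an algebra isomorphism $\kappa_i:\cH\to\cH_i$ such that, for each $f$, we have $\kappa_i(f)=f_i$ once $i$ is large. It maps the basis $\{[g]\}$ onto the corresponding basis and preserves the volumes of all double cosets.
\end{proposition}
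\begin{proof}
We have $[t][t']=[tt']$ and $[ktk']=[k][t][k']$ for $t,t'\in A^+$ and $k,k'\in K_0$, and likewise over $F_i$. So $\cH$ is generated by the $[k]$ and finitely many $[t]$. By \cite{BD}, $\cH$ is a finite module over its centre, which is a finitely generated algebra. Hence $\cH$ is Noetherian and finitely presented. The finitely many relations survive $f\mapsto f_i$ for large $i$. This gives a homomorphism $\kappa_i$ with the stated limit property, and
\[ \kappa_i([ktk'])=[k_itk_i']\qquad\text{for all }k,k'\in K_0,\ t\in A^+. \]
It commutes with $f^*(g)=\overline{f(g^{-1})}$, as one checks on generators. It preserves $f\mapsto f(1)$, because $k_itk_i'\in K_i$ if and only if $t=1$ and $kk'\in K$. So it is an $L^2$-isometry. It therefore takes distinct double cosets to distinct double cosets of the same volume.

The image is spanned by the $[g]$ with $g\in S=K_{0,i}A^+K_{0,i}$. It is stable under $*$ and under convolution, so $S$ is a subgroup. This subgroup contains $M_{0,i}$ and the $A$-conjugates of $K_i$. Hence it contains $N_i$ and $\overline N_i$, and $S=G_i$.
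\end{proof}

\subsection{Transfer of representations}\label{transfer}
Let $\Rep_K(G)$ be the category of representations generated by their $K$-fixed vectors. It is a product of Bernstein components, and $\pi\mapsto\pi^K$ is an equivalence with the category of $\cH$-modules \cite[3.9]{BD}. This also holds for $(G_i,K_i)$, since it follows from the Iwasawa decomposition, the normality of $K_i$ and Jacquet's lemma. So $\kappa_i$ gives an equivalence
\[ \Rep_K(G)\to\Rep_{K_i}(G_i),\quad\pi\mapsto\pi_i,\qquad\text{with }\iota:\pi^K\xrightarrow{\ \sim\ }\pi_i^{K_i}. \]
If $K'\subset K$ is good, its isomorphism extends $\kappa_i$ for large $i$, as one checks on generators. Thus $\pi_i$ does not depend on $K$, and $\iota$ extends to $\pi^{K'}$. Taking $K'$ small enough gives
\begin{equation}\label{equiv}
\iota(\pi(g)x)=\pi_i(g_i)\iota(x)\qquad(g_i\to g,\ x\in\pi^K,\ i\text{ large}).
\end{equation}

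The following uniformity matters. \emph{In \eqref{equiv} and in Lemmas \ref{Basic}, \ref{Induction}, \ref{IO} and \ref{Whittaker}, the lower bound on $i$ depends only on the levels and the auxiliary data, and not on the representation.} In each case it comes from finitely many conditions on the groups.

For $GL_k(E)$, $\kappa_i$ is Kazhdan's isomorphism. By \cite[Theorem 7.1]{Ga1} or \cite[Theorem 6.1]{ABPS}, every irreducible $\tau$ satisfies
\begin{equation}\label{GL}
\phi_{\tau_i}=(\phi_\tau)_i\qquad(i\text{ large}).
\end{equation}

\begin{lemma}\label{Basic}
For irreducible representations of $U(V)$, transfer preserves the level, the sign $\omega_\pi(-1)$, temperedness, square-integrability and formal degrees. It commutes with contragredients and with twisting by a given character $\mu\circ\det$.
\end{lemma}
\begin{proof}
The first two claims follow from \eqref{equiv}. The last two hold because $\kappa_i$ commutes with $f(g)\mapsto f(g^{-1})$ and with multiplication by $\mu\circ\det$; check this on generators. For $K$-fixed vectors $x,x'$ we have
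\[ \int_G|\langle\pi(g)x,x'\rangle|^r\,dg=\sum_{KgK}\vol(KgK)\,|\langle\pi([g])x,x'\rangle|^r. \]
This sum is preserved by Proposition \ref{Hecke}, and so is the sum in Schur's orthogonality relation. Finally, $G$ has compact centre, so $\pi$ is tempered if and only if its coefficients lie in $L^r$ for all $r>2$.
\end{proof}

\begin{lemma}\label{Induction}
Let $P=MU$ be a standard parabolic subgroup and $\sigma$ an irreducible representation of $M$. For large $i$ we have $(\Ind_P^G\sigma)_i=\Ind_{P_i}^{G_i}\sigma_i$, with $(\iota\varPhi)(g_i)=\iota(\varPhi(g))$ when $g_i\to g$. In the compact picture, $\iota$ is the same for all unramified twists of $\sigma$.
\end{lemma}
\begin{proof}
Take $K$ good with $\sigma^{K\cap M}\neq0$. Each induced representation lies in one Bernstein component and has non-zero fixed vectors, so they lie in $\Rep_K(G)$ and $\Rep_{K_i}(G_i)$. The $K$-fixed vectors are the functions $\varPhi:K_0/K\to\sigma^{K\cap M}$ that are equivariant under $P\cap K_0$. By \eqref{Iwasawa} and \eqref{equiv}, $\varPhi\mapsto\iota\circ\varPhi$ is a bijection onto the analogous space over $F_i$. A generator of $\cH$ acts by a finite sum $\sum_lc_l\varPhi(kg_l)$. Writing $kg_l=p_lk_l$, we have $\varPhi(kg_l)=\delta_P^{1/2}(p_l)\sigma(p_l)\varPhi(k_l)$. By \eqref{Iwasawa} and \eqref{equiv} again, these finitely many expressions are respected for large $i$.
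\end{proof}

\section{Depth and \texorpdfstring{$\gamma$}{gamma}-factors}
Here we work with $G_i=U(V_i)$, where Theorem \ref{Char0} is available.

\begin{theorem}\label{Uniform}
There is a constant $C$ such that, for all large $i$ and all $\pi\in\Irr G_i$,
\[ |\ell(\pi)-d(\cL(\pi))|\leq C. \]
\end{theorem}

Until Section \ref{bound} we omit the index $i$. The letter $C$ denotes sufficiently large constants, independent of $i$ and of all other variables. Such constants exist for the following reasons. The elements $\theta_i$, the Gram matrices and their inverses, and the conductors of $\psi_i$ and $\omega_{E_i/F_i}$ are bounded. Also, the trace forms on the $\g_i$ converge to a non-degenerate form.

\subsection{Characters of congruence subgroups}
Put $\g_a=\{X\in\g:v(X)\geq a\}$. Its annihilator under $\psi(\tr XY)$ satisfies $\g_{-a+C}\subset\g_a^\perp\subset\g_{-a-C}$. Let $a\geq C$. By \eqref{cayley}, $\cay:\g_a\to K(a)$ is a bijective isometry, and so it preserves measure. For $X,Y\in\g_a$ we have $\cay(X)\equiv1+X$ and $\cay(X)\cay(Y)\equiv\cay(X+Y)$ modulo $\varpi_E^{2a-C}$. So every $\xi\in\g$ with $v(\xi)\geq-2a+C$ defines a character
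\[ \psi_\xi(\cay(Y))=\psi(\tr\xi Y) \]
of $K(a)$. If $a\leq b\leq2a-C$, then $K(a)/K(b)$ is abelian, and its characters are the $\psi_\xi$ with $\xi\in\g_b^\perp$. We regard the trace zero elements of $E$ as scalars in $\g$.

\begin{lemma}\label{Twist}
Let $a\geq C$, and let $c\in E$ have trace zero, with $-2a+C\leq v(c)\leq-a-C$. There is a character $\mu_c$ of $E^1$ with $\mu_c\circ\det=\psi_c$ on $K(a)$. The slope $t(c)$ of $\wt\mu_c$ is $-v(c)$ plus a bounded constant independent of $c$. If $t(c)$ is not among the slopes $t_j$ of $\phi\in\Phi(n)$, then
\[ \gamma(s,\phi\wt\mu_c,\psi_E)=\mathrm{const}\cdot|c|^{-ns}\,q_E^{-s\Sigma(\phi,c)},\qquad\Sigma(\phi,c)=\sum_{j=1}^n\max(t_j-t(c),0). \]
\end{lemma}
\begin{proof}
Define $\mu_c(\cay(y))=\psi(cy)$ for $y\in E$ of trace zero with $v(y)\geq a$, and extend this character to $E^1$. The first claim holds because $\det\cay(Y)\equiv1+\tr Y$ modulo $\varpi_E^{2a-C}$. For $v(x)\geq a$ we get
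\[ \wt\mu_c(1+x)=\psi(c(x-\bar x))=\psi_E(cx). \]
Let $n_\psi$ be the largest integer such that $\psi_E$ is trivial on $\varpi_E^{-n_\psi}\cO_E$. Then $\wt\mu_c$ has conductor $t(c)+1=-v(c)-n_\psi$. The slopes of $\phi\wt\mu_c$ are the positive numbers $\max(t_j,t(c))$. So there are no $L$-factors, and the Artin conductor is $n(t(c)+1)+\Sigma(\phi,c)$. The formula follows.
\end{proof}

\subsection{A computation of the doubling factor}
The group $GL(V)$ acts on the invertible elements of $\g$ by $\xi\mapsto x^*\xi x$. There are two orbits, distinguished by $\det\xi$ modulo norms.

\begin{lemma}\label{Doubling}
Let $a\geq C$, and let $\xi\in\g$ be invertible, with $v(\xi)\geq-2a+C$ and $v(\xi^{-1})\geq a+C$. If $\pi\in\Irr G$ contains the character $\psi_\xi$ of $K(a)$, then
\[ \Gamma(s,\pi,1)=B_O(s)\,|\det\xi|^{-s}, \]
where $B_O$ depends only on $i$ and on the orbit $O$ of $\xi$.
\end{lemma}
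\begin{proof}
Take $\mathrm{Re}\,s\gg0$, and let $u_s(Z)=|\det Z|^{s-n/2}$ on $\g$. The map $Z\mapsto xZx^*$ multiplies the measure by $|\det x|^n$. So the Fourier transform of $u_s$, as a distribution, satisfies $\hat u_s(x^*\zeta x)=|\det x|^{-2s}\hat u_s(\zeta)$. On each open orbit $O$ it is therefore a function $b_O(s)|\det\zeta|^{-s}$.

The hypothesis on $\xi^{-1}$ ensures that, for $\zeta\in\xi+\g_a^\perp$, the ratio $\det\zeta/\det\xi\in F^\times$ is close enough to $1$ to be a unit and a norm. Hence $\hat u_s$ equals $b_O(s)|\det\xi|^{-s}$ on this coset.

Let $f$ be $\psi_\xi^{-1}$ on $K(a)$ and zero elsewhere, so that $\pi(f)\neq0$. The function $\wt f(Y)=1_{\g_a}(Y)\psi(-\tr\xi Y)$ is the average of $\psi(-\tr\zeta Y)$ over $\zeta\in\xi+\g_a^\perp$. Thus $u_s*\wt f=b_O(s)|\det\xi|^{-s}\wt f$. Now \eqref{cayley} gives, for $\chi=1$,
\[ (D_s*f)(\cay(X))=|\det(1-\bar\theta X)|^{n/2-s}\,(u_s*\wt f)(X)=b_O(s)\,|\det\xi|^{-s}f(\cay(X)), \]
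because $|\det(1-\bar\theta X)|=1$ on $\g_a$. The image of $\cay$ is dense, so $D_s*f=b_O(s)|\det\xi|^{-s}f$. The lemma follows from \eqref{kernel} and rational continuation.
\end{proof}

\begin{proposition}\label{Key}
Let $\pi\in\Irr G$ have parameter $\phi$ and contain the character $\psi_\xi$ of $K(a)$, where $v(\xi)\geq-2a+C$. Let $a,c$ be as in Lemma \ref{Twist}, with $t(c)$ not a slope of $\phi$. Suppose that $\xi+c$ is invertible and $v((\xi+c)^{-1})\geq a+C$. Then
\[ \Sigma(\phi,c)+v\big(\det(1+c^{-1}\xi)\big) \]
depends only on $i$ and on the orbit of $\xi+c$.
\end{proposition}
\begin{proof}
The twist $\pi\otimes(\mu_c\circ\det)$ contains $\psi_{\xi+c}$. By properties (3) and (9), its standard $\gamma$-factor for $\chi=1$ is $\gamma(s,\phi\wt\mu_c,\psi_E)$. Compare Lemma \ref{Twist} with Lemma \ref{Doubling}, using \eqref{gamma}.
\end{proof}

\subsection{Proof of Theorem \ref{Uniform}}\label{bound}
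\underline{STEP I:} $d(\phi)\leq\ell(\pi)+C$. Take $\xi=0$ and $c=\delta_i(\varpi_{E_i}\bar\varpi_{E_i})^{-k}$. These scalars all lie in one orbit. Suppose that $-v(c)\geq\ell(\pi)+C$ and that $t(c)$ is not a slope of $\phi$. Then Proposition \ref{Key} applies with $a=\max(\ell(\pi),\lceil-2v(c)/3\rceil)$. So $\Sigma(\phi,c)$ has the same value for all such $k$, and letting $k\to\infty$ shows that this value is $0$. Among the first $n+1$ values of $k$ with $-v(c)\geq\ell(\pi)+C$, one avoids the slopes of $\phi$. For it, $d(\phi)\leq t(c)\leq\ell(\pi)+C$.

\medskip
\underline{STEP II:} $\ell(\pi)\leq d(\phi)+C$. If not, then along a subsequence there are $\pi^i\in\Irr G_i$, with levels $b_i$ and parameters $\phi^i$, such that $b_i-d(\phi^i)\to\infty$. Put $a_i=\lceil2b_i/3\rceil$. The $K(b_i)$-fixed space of $\pi^i$ contains an eigenvector $x_i$ for $K(a_i)$, with character $\psi_{\xi_i}$ and $v(\xi_i)\geq-b_i-C$. Let $r_i=[b_i/v(\varpi)]$. Passing to a subsequence, we may assume that $\varpi_i^{r_i}\xi_i\to\xi\in\g$, where $\g$ is now the Lie algebra over $F$.

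We claim that $\xi$ is nilpotent. Otherwise the polynomial $\det(c+\xi)$ has a non-zero term of degree less than $n$. Letting $c$ tend to $0$, we find three non-zero $c\in E$ of trace zero for which $v(\det(1+c^{-1}\xi))$ takes three distinct finite values. For each of them choose $c_i\in E_i$ of trace zero with $\varpi_i^{r_i}c_i\to c$. Then
\[ v(c_i)=-b_i+O(1),\qquad v((\xi_i+c_i)^{-1})=b_i+O(1),\qquad t(c_i)=b_i+O(1). \]
For large $i$, Proposition \ref{Key} therefore applies, and $\Sigma(\phi^i,c_i)=0$ since $t(c_i)>d(\phi^i)$. Moreover $v(\det(1+c_i^{-1}\xi_i))=v(\det(1+c^{-1}\xi))$. We obtain three values from only two orbits. This contradiction proves the claim.

Next, $\xi$ has $G$-conjugates arbitrarily close to $0$. Indeed, if $\xi^k\neq0=\xi^{k+1}$ with $k\geq1$, then $X=\xi^kV$ is totally isotropic, $\xi X=0$, and $\xi V\subset X^\perp$. By induction applied to $X^\perp/X$, the element $\xi$ lies in the Lie algebra of the unipotent radical of a parabolic $F$-subgroup. A cocharacter then contracts it to $0$.

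Choose $g\in G$ with $v(g\xi g^{-1})$ sufficiently large, and choose $g_i\to g$. For large $i$ we have $g_i\xi_ig_i^{-1}\in\g_{b_i-1}^\perp$. Since $b_i-a_i\to\infty$, we also have $g_i^{-1}K(b_i-1)g_i\subset K(a_i)$. As $\cay$ commutes with conjugation, $\pi^i(g_i)x_i$ is fixed by $K(b_i-1)$. This contradicts the definition of $b_i$. \qed

\section{Preparations for the construction}
\subsection{Intertwining operators}
Let $P=MU$ and $\sigma_s=\tau_s\boxtimes\pi_0$ be as in Section \ref{factors}, with $\tau$ and $\pi_0$ irreducible. By \eqref{equiv}, $(w\sigma)_i=w\sigma_i$ with the same map $\iota$.

\begin{lemma}\label{IO}
For $K$ good and small, and $i$ large, we have $\iota\,\cM(\wt w,\sigma_s)=\cM(\wt w_i,\sigma_{i,s})\,\iota$ on $K$-fixed vectors, as rational functions. The same holds for $\wt w^{-1}$. In particular $\mu_\psi(\sigma_s)=\mu_{\psi_i}(\sigma_{i,s})$.
\end{lemma}
\begin{proof}
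For generic $s$, the representations $\Ind\sigma_s$ and $\Ind w\sigma_s$ are irreducible \cite[VI.8.5]{Ren}. By Lemma \ref{Induction}, the two sides are then homomorphisms between the same simple $\cH$-modules. So it suffices to compare one non-zero value.

Take $x\neq0$ in $\sigma$ fixed by $\wt w^{-1}(K\cap M)\wt w$. Let $\varPhi$ be the $K$-fixed section supported on $P\wt w^{-1}K=P\wt w^{-1}(K\cap U)$ with $\varPhi(\wt w^{-1})=x$. Then $\cM(\wt w,\sigma_s)\varPhi(1)=\vol(K\cap U)\,x$. By compactness and Lemma \ref{Induction}, $\iota\varPhi$ is the analogous section attached to $\iota x$. So the value over $F_i$ is $\vol(K\cap U)\,\iota x$, as required.
\end{proof}

\subsection{Whittaker functionals}
\begin{lemma}\label{Whittaker}
Let $G=U(V^+)$ or $GL_k(E)$, and let $K$ be good. For large $i$ and all $\pi\in\Rep_K(G)$, there is an isomorphism of twisted coinvariants $\pi_{N,\psi_N}\simeq(\pi_i)_{N_i,\psi_{N_i}}$ compatible with $\iota$ on $\pi^K$.
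\end{lemma}
\begin{proof}
Let $\mathcal G=C_c^\infty(G/K)_{N,\psi_N}$, a right $\cH$-module, and let $e_g$ be the class of $1_{gK}$. Since $\pi=C_c^\infty(G/K)\otimes_\cH\pi^K$, we have $\pi_{N,\psi_N}=\mathcal G\otimes_\cH\pi^K$. Up to a fixed normalization, the image of $x\in\pi^K$ is $e_1\otimes x$. So it suffices to find an $\cH$-isomorphism $\mathcal G\to\mathcal G_i$ taking $e_1$ to $e_1$.

Call $t\in A$ \emph{relevant} if $\psi_N$ is trivial on $t(K\cap N)t^{-1}$. If $t$ is not relevant, then $e_{tk}=0$ for $k\in K_0$. The $e_{tk}$, with $t$ relevant and $k\in(N\cap K_0)\backslash K_0/K$, form a basis of $\mathcal G$.

Let $\lambda_j$ be the coordinates of $t$ in terms of the fundamental coweights, ignoring the centre. There is $C$, independent of $i$, with two properties. If some $\lambda_j<-C$, then $t$ is not relevant. If $\lambda_j\geq C$, then the $j$-th simple root contributes trivially to $\psi_N$ on $t(K\cap N)t^{-1}$. Hence relevance is decided by finitely many conditions, and it is the same over $F$ and $F_i$ for large $i$. Moreover the relevant elements form a finite union of sets $t'A^+$.

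For $t'$ relevant and $t\in A^+$, the Iwahori factorization gives $e_{t'}[t][k]=e_{t'tk}$. So $\mathcal G$ is generated by finitely many $e_{t'}$. It is finitely presented, as $\cH$ is Noetherian. Each relation says that finitely many integrals over compact open subsets of $N$ vanish, so it also holds over $F_i$ for large $i$. We obtain an $\cH$-linear map $\mathcal G\to\mathcal G_i$. By the last formula it sends $e_{tk}$ to $e_{tk_i}$ for every relevant $t$, so it maps a basis onto a basis.
\end{proof}

\subsection{Normalized intertwining operators}\label{NIO}
Let $\tau$ be a unitary discrete series, let $\pi_0$ be tempered, and let $\phi_0$ be a tempered parameter assigned to $\pi_0$. Let $\lambda(w,\psi)$ be the Langlands constant $\lambda(E/F,\psi)$ raised to the power $k(k-1)/2$ for $n$ even, and $k(k+1)/2$ for $n$ odd. Following \cite[\S7]{GI2} and \cite[\S5.2]{CZ}, put
\[ \mathcal R(s)=\lambda(w,\psi)^{-1}\,\gamma(s,\phi_\tau\otimes\phi_0^\vee,\psi_E)\,\gamma(2s,As^{(-1)^n}\circ\phi_\tau,\psi)\,\cM(\wt w,\tau_s\boxtimes\pi_0). \]
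Suppose that $\tau$ is conjugate self-dual. Let $\mathcal A_w:w\tau\to\tau$ be the isomorphism that preserves a non-zero $\psi_N$-Whittaker functional $\Lambda$. If $\mathcal R(s)$ is holomorphic at $0$, put
\[ R(w,\tau\boxtimes\pi_0)=(\mathcal A_w\otimes1)\circ\mathcal R(0). \]

\begin{lemma}\label{Normalized}
Suppose that $\pi_{0,i}$ has parameter $\phi_{0,i}$, and that $i$ is large in terms of $\tau$, $\ell(\pi_0)$ and $d(\phi_0)$. Then $R(w,\tau\boxtimes\pi_0)$ is defined, and it corresponds to $R(w,\tau_i\boxtimes\pi_{0,i})$ under transfer.
\end{lemma}
\begin{proof}
The normalizing factors agree, by Section \ref{Deligne} and \eqref{GL}. So Lemma \ref{IO} matches the operators $\mathcal R(s)$ on $K$-fixed vectors. They are holomorphic at $0$ over $F_i$, hence over $F$, because these vectors generate the induced representation for every $s$. By Lemma \ref{Whittaker}, $\Lambda_i\circ\iota=\Lambda$ on vectors of any given level, for a suitable Whittaker functional $\Lambda_i$. The transfer of $\mathcal A_w$ multiplies $\Lambda_i$ by a scalar. Evaluating on one vector with $\Lambda(x)\neq0$ shows that the scalar is $1$.
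\end{proof}

\subsection{Doubling integrals}
\begin{lemma}\label{GammaLimit}
Fix $\pi\in\Irr U(V)$ and $\chi$. Each Laurent coefficient of $\Gamma(s,\pi_i,\chi_i)$ equals that of $\Gamma(s,\pi,\chi)$ for large $i$. The orders of these series at $z=0$ are bounded below.
\end{lemma}
\begin{proof}
Use convergent Witt bases of the spaces $V_i^\square$ adapted to the two Lagrangians of Section \ref{factors}, scaling the form by $\delta_i$ if $n$ is odd. Choose $f$ with $\pi(f)\neq0$.

We have $\iota\varPhi_{f,s}=\varPhi_{f_i,s}$ for large $i$. This can be tested on sequences $k_i\to k$ in the maximal compact subgroups. If $k=p(g,1)$, then $k_i=p_i(g_i,1)$ with $p_i\to p$ and $g_i\to g$. If $k$ is outside the open orbit, both sections vanish at these points for large $i$.

By Lemma \ref{IO}, the expansion \eqref{expand} over $F_i$ has the same coefficients $\alpha_l(s)$. The functions $u_l$ and $h$ take the same values along convergent sequences. The functions $h$ are proper and bounded below uniformly in $i$, by their description in terms of minors. Hence the orders are bounded below, and $(f_i)^{(j)}=(f^{(j)})_i$ for each $j$ and large $i$. Now apply \eqref{equiv}.
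\end{proof}

\section{Constructions}
\subsection{Construction of $\cL$ and $\mathcal J_\sW$}
We first recall why Plancherel measures determine parameters; compare \cite[Lemma A.6]{GI2} and \cite{DHKM}.

\begin{lemma}\label{Converse}
Let $\phi$ be an $n$-dimensional representation of $WD_E$ of depth at most $d$. Let $\rho$ run over the irreducible representations of $W_E$ of dimension at most $n$ and depth at most $d$, up to unramified twist. The zeros and poles of the functions
\[ \gamma(s,\rho\otimes\phi^\vee,\psi_E)\,\gamma(-s,\rho^\vee\otimes\phi,\psi_E^{-1}) \]
determine $\phi^{ss}$. Among tempered parameters they determine $\phi$.
\end{lemma}
\begin{proof}
Let $m(s)$ be the multiplicity of $\rho|\cdot|^s$ in $\phi^{ss}$. The order of the function at $s$ is $2m(s)-m(s-1)-m(s+1)$. Since $m$ has finite support on each coset of $\mathbb Z$, these orders determine $m$. A tempered $\phi$ is recovered from $\phi^{ss}$ by removing the longest strings $\rho|\cdot|^{-a},\dots,\rho|\cdot|^a$ one at a time.
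\end{proof}

\begin{proposition}\label{Stable}
For each good $K\subset U(V^\epsilon)$ there is $i_0$ with the following property. For every irreducible tempered $\pi\in\Rep_K$ there is a pair $(\phi,\eta)$ over $F$, with $\phi$ tempered, such that
\[ \pi_i=\pi(\phi_i,\eta)\qquad\text{for all }i\geq i_0. \]
\end{proposition}
\begin{proof}
By Lemma \ref{Basic} and Theorem \ref{Uniform}, $\pi_i$ is tempered and its parameter has depth at most some $d=d(K)$. By Section \ref{Deligne}, this parameter is the transfer of a tempered $\phi^{(i)}\in\Phi(n)$ of depth at most $d$. Let $\eta^{(i)}$ be the character attached to $\pi_i$.

Up to unramified twist, there are finitely many discrete series $\tau$ of the groups $GL_k(E)$, $k\leq n$, with $d(\phi_\tau)\leq d$. Finitely many of the twists are conjugate self-dual. Let $T$ be a finite set containing these and a unitary representative of each twist class. Take $i_0$ so large that \eqref{GL} and Lemmas \ref{IO} and \ref{Normalized} apply to all $\tau\in T$ and all the $\pi$ in question. This is possible by the uniformity noted in Section \ref{transfer}.

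For $\tau\in T$ we have $\mu_\psi(\tau_s\boxtimes\pi)=\mu_{\psi_i}(\tau_{i,s}\boxtimes\pi_i)$. By (4) over $F_i$, this is the right hand side of (4) formed with $\phi^{(i)}$. The left hand side does not involve $i$. So by Lemma \ref{Converse}, $\phi^{(i)}=\phi$ is independent of $i\geq i_0$.

Let $a_\tau$ be a basis element of $\cS_\phi$, so that $\tau\in T$. By (7) over $F_i$, the operator $R(w,\tau_i\boxtimes\pi_i)$ is the scalar $\epsilon^k\eta^{(i)}(a_\tau)$. By Lemma \ref{Normalized} it corresponds to $R(w,\tau\boxtimes\pi)$, formed with $\phi$. Hence $\eta^{(i)}$ is independent of $i$ as well.
\end{proof}

For tempered $\pi$ we define $\cL(\pi)=\phi$ and $\mathcal J_\sW(\pi)=\eta$. These do not depend on $K$.

\subsection{Exhaustion of the packets}
\begin{proposition}\label{Bijective}
The map $\pi\mapsto(\phi,\eta)$ is a bijection from the tempered irreducible representations of $U(V^+)$ and $U(V^-)$ to the pairs with $\phi$ tempered.
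\end{proposition}
\begin{proof}
If $\pi$ and $\pi'$ give the same pair, then $\pi_i\simeq\pi_i'$ for large $i$, and so $\pi\simeq\pi'$.

Conversely, let $(\phi,\eta)$ be given, and put $\epsilon=\eta(z_\phi)$. By Theorem \ref{Uniform}, the level of $\pi(\phi_i,\eta)$ is at most $d(\phi)+C$ for all large $i$. So there is one good $K\subset U(V^\epsilon)$ such that $\pi(\phi_i,\eta)\in\Rep_{K_i}$ for all large $i$. Fix such an $i$, larger than the $i_0$ attached to $K$. Let $\pi\in\Rep_K$ be the representation with $\pi_i=\pi(\phi_i,\eta)$. It is tempered by Lemma \ref{Basic}, and its pair is $(\phi,\eta)$ by Proposition \ref{Stable}.
\end{proof}

\subsection{From tempered to non-tempered}
For non-tempered $\phi$ we define $\pi(\phi,\eta)$ by (8). The Langlands classification holds in every characteristic \cite[VII.4]{Ren}. Together with the LLC for $GL_k(E)$, it shows that $(\phi,\eta)\mapsto\pi(\phi,\eta)$ is a bijection as in Theorem \ref{Main}.

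\begin{proposition}\label{Limit}
For every pair $(\phi,\eta)$ we have $\pi(\phi,\eta)_i=\pi(\phi_i,\eta)$ for large $i$.
\end{proposition}
\begin{proof}
For tempered $\phi$ this is Proposition \ref{Stable}. In general, Lemma \ref{Induction} and \eqref{GL} show that the standard module of $(\phi,\eta)$ transfers to that of $(\phi_i,\eta)$. Transfer is an equivalence of categories, so it preserves the irreducible quotient. Now use (8) over $F_i$.
\end{proof}

\section{Completion of the proof}
\subsection{Local intertwining relation}
Let $\tau$ and $\pi_0$ be as in (7). For large $i$, Lemma \ref{Induction}, Proposition \ref{Limit} and (7) over $F_i$ give
\[ \big(\Ind(\tau\boxtimes\pi_0)\big)_i=\Ind\big(\tau_i\boxtimes\pi(\phi_{0,i},\eta_0)\big)=\bigoplus_\eta\pi(\phi_i,\eta)=\Big(\bigoplus_\eta\pi(\phi,\eta)\Big)_i. \]
This gives the decomposition over $F$. By Lemma \ref{Normalized}, $R(w,\tau\boxtimes\pi_0)$ is defined and acts on each summand by the same scalar as over $F_i$. This proves (7).

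\subsection{The remaining properties}
Property (8) holds by construction. For the others we combine Proposition \ref{Limit}, Section \ref{Deligne} and the same property over $F_i$. This gives (5) at once. It gives (1), (2), (9) and (10) by Lemma \ref{Basic}, (4) by Lemma \ref{IO} and \eqref{GL}, and (6) by Lemma \ref{Whittaker}.

For (3), let $\gamma_0(s)$ be the product in \eqref{gamma}. For large $i$ we have
\[ \omega_\pi(-1)\,\Gamma(s,\pi_i,\chi_i)\,\gamma_0(s)=\Gamma(s,\mathbf 1,\chi_i)\,\gamma(s+\tfrac12,\phi\chi,\psi_E), \]
and the two Galois-theoretic factors here are independent of $i$. By Lemma \ref{GammaLimit} we may pass to the limit coefficient by coefficient. So the identity holds over $F$.

If $\Gamma(s,\mathbf 1,\chi)$ were zero, then $\Gamma(s,\pi,\chi)$ would vanish for every $\pi$. Every $f^{(j)}$ would then act by zero in all irreducible representations, and hence be zero. This contradicts \eqref{kernel}, since $D_s\neq0$. So \eqref{gamma} makes sense, and (3) follows.

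Proposition \ref{Limit} also shows that the assertions about the dependence on $\psi$ pass from $F_i$ to $F$. Finally, transfer preserves $\ell(\pi)$ and $d(\phi)$, so Theorem \ref{Uniform} implies Theorem \ref{Depth}.

\subsection{Uniqueness}
Consider any family of bijections with properties (1)--(10). For tempered $\pi$, properties (2) and (4) determine $\phi$, by Lemma \ref{Converse}. This fixes the operators $R(w,\tau\boxtimes\pi)$, and then (7) determines $\eta(a_\tau)$ for each basis element $a_\tau$. Property (8) determines the rest. In particular the correspondence does not depend on the approximating sequence. This completes the proof of Theorem \ref{Main}. \qed

\subsection{Two consequences}
\begin{corollary}
Over any non-Archimedean local field, a discrete series $\pi$ of $U(V^\pm)$ with parameter $\phi$ has formal degree
\[ \deg(\pi)=\frac{|\gamma(0,\mathrm{Ad}\circ\phi,\psi)|}{|\cS_\phi|}. \]
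\end{corollary}
\begin{proof}
In characteristic $0$ this is \cite[Theorem 3]{BP}. Both sides are preserved by transfer, by Lemma \ref{Basic}, Section \ref{Deligne} and Proposition \ref{Limit}.
\end{proof}

\begin{corollary}
Let $F$ have positive characteristic, and fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. The Genestier--Lafforgue parameter of $\pi\in\Irr U(V^+)$, restricted to $W_E$, is $\cL(\pi)^{ss}$. Hence their parametrization for $U(V^+)$ is surjective and has finite fibres.
\end{corollary}
\begin{proof}
Let $\tau$ and $\pi$ be supercuspidal. By \cite[Theorem 6.1]{GLo} and the local-global compatibility of \cite{GLa}, formula (4) holds with the Genestier--Lafforgue parameter of $\pi$ in place of $\phi$. This extends to all $\pi$, since Plancherel measures are multiplicative and the parametrization of \cite{GLa} is compatible with parabolic induction. Lemma \ref{Converse} now gives the first assertion. The second follows because every packet is finite and meets $\Irr U(V^+)$, and only finitely many $\phi$ have a given $\phi^{ss}$.
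\end{proof}

\end{document}
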